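\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\subs}{\subseteq}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ad}{\operatorname{Ad}}

\numberwithin{equation}{section}

\title[Similar copies of finite configurations]{Similar copies of finite configurations in dense subsets of the integer lattice}
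\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a quantitative multidimensional Szemer\'edi theorem up to rotation. For every $d\geq2$ and every finite $F\subs\Z^d$, a subset of $[N]^d$ with no similar copy of $F$ has density $O(\exp(-(\log\log N)^c))$. No additional dimensions are needed, and in a set of fixed density the rotation can be taken within $N^{-\gamma}$ of the identity. The same density bound holds for all barycentric configurations in metrics defined by forms of higher degree in many variables. Both results follow from a theorem which finds, in a set of density $\de$, a homothetic copy of one of any $\de^{-C}$ configurations in general position.
\end{abstract}

\maketitle

\section{Introduction.}
Euclidean Ramsey theory, which goes back to Erd\H{o}s et al.\ \cite{EGMRSS}, asks which finite configurations must appear, in some position, in every large subset of space. Bourgain \cite{Bou} found isometric copies of all large dilates of a lower-dimensional simplex in sets of positive density, and Magyar \cite{Mag09} obtained an analogue in the integer lattice. By an example of Graham \cite{Gra}, the scale can be prescribed in this way only for spherical configurations. If the scale is left free there is no such restriction. The theorem of Furstenberg and Katznelson \cite{FK} gives a homothetic copy of any finite $F\subs\Z^d$ in every set $A\subs[N]^d$ of density $\de$, once $N$ is large. The problem is then to say how large.

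For homothetic copies, good bounds are known when $F$ is collinear \cite{Gow01,LSS2,OAI} or has three points \cite{JLLOS}. In general the bounds come from hypergraph regularity \cite{Gow07,NRS}, and they climb the Ackermann hierarchy as $|F|$ grows.

Allowing rotations has helped in special cases. Prendiville \cite{Pre} treated four-term matrix progressions, and so showed that density $C(\log\log N)^{-c}$ forces a square in $[N]^2$. For simplices in sufficiently high dimension, Lott, Magyar and Ponagandla \cite{LMP} obtained a power saving. Products of simplices are studied in \cite{LM22}. Recently Magyar \cite{Mag26}, changing the metric as in \cite{CMP}, showed that $N\geq\exp\exp(C\de^{-C})$ suffices for a simplex together with its barycenter. His result is for high dimensions and for metrics defined by forms of degree at least four, and it leaves general barycentric configurations open. To our knowledge, nothing better than the homothetic bound has been available for similar copies of a general configuration. We give a bound of fixed exponential height for every configuration in every dimension.

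We write $[N]=\{1,\dots,N\}$, and throughout $0<\de\leq1/3$. Then $\log(1/\de)>1$, so constant factors can be absorbed by increasing $C$ in expressions such as $\de^{-C}$ and $\log^C(1/\de)$.

\subsection{The Euclidean metric.}
Our main result is the following.

\begin{thm}\label{thm:main}
Let $d,m\geq2$. There is a constant $C=C(d,m)$ with the following property. Let $F\subs\Z^d\cap[-R,R]^d$ have $m$ points, let $0<\sigma\leq1/3$, and suppose that
\[
N\geq (R/\sigma)^{\exp(\log^C(1/\de))}.
\]
Then every $A\subs[N]^d$ with $|A|\geq\de N^d$ contains a set $x+\lambda UF$, where $x\in\Z^d$, $\lambda\in\N$, $U\in SO(d,\Q)$ and $\|U-I\|\leq\sigma$.
\end{thm}

In particular, if $A\subs[N]^d$ contains no similar copy of $F$, then
\begin{equation}\label{eq:density}
|A|\ll_F N^d\exp\bigl(-(\log\log N)^c\bigr),\qquad c=c(d,m)>0.
\end{equation}
This applies, for instance, to a cube, to a $k\times k\times k$ grid, or to a tetrahedron with its barycenter in $\Z^3$. The bound on $N$ is polynomial in $R/\sigma$. Thus for fixed $\de$ and large $N$, the copy is exactly similar to $F$ and is rotated by at most $N^{-\gamma}$, with $\gamma=\gamma(\de,d,m)>0$.

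\subsection{Metrics of higher degree.}
As in \cite{Mag26}, let $Q\in\Z[x_1,\dots,x_d]$ be a positive-definite, convex, non-singular form of even degree $r\geq4$, so that $Q^{1/r}$ is a norm. For $u=(u_0,\dots,u_k)$, $k\geq1$, put
\[
\Phi(u):=\bigl(Q(u_i-u_j)\bigr)_{i<j}\in\R^E,\qquad E:=\binom{k+1}{2}.
\]
A non-degenerate simplex $\Delta\in(\Z^d)^{k+1}$ is \emph{$Q$-regular} if the Jacobian of $\Phi$ has rank $E$ at $\Delta$. A \emph{barycentric pattern} is a finite set $\cP\subs\Q^{k+1}$ of vectors with coordinate sum one which contains the unit vectors. We write $\cP(u):=\{\sum_i b_iu_i:\ b\in\cP\}$. An example is the set of barycenters of all faces of $u$.

\begin{thm}\label{thm:forms}
Let $\Delta$ be $Q$-regular, let $\cP$ be a barycentric pattern, and suppose that
\[
d-E\geq E(E+1)(r-1)2^{r-1}.
\]
There is $C=C(Q,\Delta,\cP)$ such that, if $N\geq\exp\exp(\log^C(1/\de))$, then every $A\subs[N]^d$ with $|A|\geq\de N^d$ contains $\cP(u)$ for a non-degenerate simplex $u$ with $\Phi(u)=\lambda\Phi(\Delta)$, $\lambda\in\N$.
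\end{thm}

This extends \cite[Theorem 1.7]{Mag26} from the barycenter to all barycentric patterns. It also replaces $\de^{-C}$ by $\log^C(1/\de)$ in the bound, and removes the $p$-adic hypotheses.

\subsection{Configurations in general position.}
A \emph{configuration} is a tuple $v=(v_1,\dots,v_m)\in(\Z^d)^m$, and its \emph{height} is $\max_i|v_i|_\infty$. A \emph{homothetic copy} of $v$ is a set $\{x+tv_1,\dots,x+tv_m\}$ with $x\in\Z^d$ and $t\in\N$.

\begin{defn}
Configurations $v^{(1)},\dots,v^{(J)}$ are in \emph{general position} if, for each $i\neq j$, any $d$ or fewer of the vectors $v_i^{(y)}-v_j^{(y)}$, $y\in[J]$, are linearly independent.
\end{defn}

\begin{thm}\label{thm:general}
Let $d\geq1$ and $m\geq2$. There is $C=C(d,m)$ with the following property. Let $v^{(1)},\dots,v^{(J)}$ be configurations in general position of height at most $K$, where $K\geq2$, and suppose that
\[
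J\geq\de^{-C},\qquad N\geq K^{\exp(\log^C(1/\de))}.
\]
Then every $A\subs[N]^d$ with $|A|\geq\de N^d$ contains a homothetic copy of one of the $v^{(y)}$.
\end{thm}

For $d=1$ this is essentially the theorem of Leng, Sah and Sawhney \cite{LSS2}. We record two further consequences. The first says that in the plane all but a bounded number of orientations are good. The second extends \cite{Pre} to any number of terms.

\begin{cor}\label{cor}
Let $A\subs[N]^d$ with $|A|\geq\de N^d$.
\begin{enumerate}
\item Let $d=2$, let $F\subs\Z[i]$ consist of $m\geq2$ points of modulus at most $R$, and let $K\geq2$. Suppose that $N\geq(RK)^{\exp(\log^C(1/\de))}$, with $C=C(m)$. Then the nonzero $z\in\Z[i]$, $|z|\leq K$, for which $A$ contains no homothetic copy of $zF$ lie on at most $\de^{-C}$ lines through the origin.
\item Let $M_1,\dots,M_m$ be integer $d\times d$ matrices with non-singular pairwise differences. Suppose that $N\geq\exp\exp(\log^C(1/\de))$, with $C$ depending on the matrices. Then $A$ contains $x+M_1z,\dots,x+M_mz$ for some $x,z\in\Z^d$, $z\neq0$.
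\end{enumerate}
\end{cor}

The proof of Theorem \ref{thm:general} is a density increment argument. The number of homothetic copies of one configuration is controlled only by a box norm, which measures uniformity along the edges of that configuration. This is what forces hypergraph methods on the homothetic problem. Our observation is that, after averaging over just $\de^{-C}$ configurations in general position, the count is controlled by an ordinary Gowers norm on subgrids. These finitely many configurations are also unaffected by passing to a subgrid, so the argument can be iterated.

That averaging over rotations should lead to nilsystems is suggested by Ziegler's theorem on approximate copies in $\R^d$ \cite{Zie}. We obtain the control by concatenation of box norms. This was introduced by Tao and Ziegler \cite{TZ}, and we use the polynomial form due to Kuca \cite{Kuca} and to Kravitz, Kuca and Leng \cite{KKL}. The increment follows the scheme of \cite{GT09,LSS2}. It rests on the quasipolynomial inverse theorem \cite{LSS1}, on a $d$-dimensional version of the partition lemma of \cite{LSS2}, and on the minimax proof of the dense model theorem \cite{Gow10,RTTV}. We prove the versions of the concatenation, partition and dense model statements that we need.

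\section{Further questions}

The bound \eqref{eq:density} is probably not sharp. If one point of $F$ lies in the convex hull of the others, Behrend's construction \cite{Beh} gives sets of density $\exp(-C\sqrt{\log N})$ with no similar copy of $F$. Quasipolynomial bounds for arithmetic progressions have recently been obtained in \cite{OAI}, and it is natural to expect them in Theorem \ref{thm:general} as well. We do not prove this.

Our results also give no new bound for a single prescribed orientation. Indeed, Theorem \ref{thm:general} with $J$ independent of $\de$ would settle the homothetic problem. If $A$ has no homothetic copy of $F$, one could apply it to an intersection of random translates of $J$ rotated and dilated copies of $A$, which has density $\gg\de^J$. Finally, we make no attempt to prescribe the scale $\lambda$.

\section{Families in general position}

In this section we deduce the other results from Theorem \ref{thm:general}. Corollary \ref{cor} is immediate. In part (1), non-parallel numbers $z$ give configurations $zF$ in general position. In part (2), take $v_i^{(y)}=M_i(1,y,\dots,y^{d-1})^T$. For the remaining statements we use the following criterion.

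\begin{lem}\label{lem:greedy}
Let $v$ be a random configuration. Suppose that
\[
\mathbb P(v_i-v_j\in V)<m^{-2}J^{1-d}
\]
for all $i\neq j$ and every proper subspace $V\subset\Q^d$. Then $v$ has $J$ values in general position.
\end{lem}

\begin{proof}
Suppose $J'<J$ values have been chosen. For each pair $i<j$, the next value has to avoid the subspaces spanned by $\min(J',d-1)$ of the earlier difference vectors. There are at most $J^{d-1}$ of these, so the union bound applies.
\end{proof}

\subsection{Rational rotations.}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $J=\lceil\de^{-C}\rceil$, with $C$ from Theorem \ref{thm:general}, and put
\[
Y:=2dm^2J^{d-1},\qquad Z:=\lceil 2dY/\sigma\rceil.
\]
Let $S$ be a random skew-symmetric matrix whose entries above the diagonal are independent and uniform in $[Y]$. Define
\[
U_S:=(ZI+S)(ZI-S)^{-1}\in SO(d,\Q),\qquad \lambda_S:=\det(ZI-S)\in\N.
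\]
Since $U_S-I=2S(ZI-S)^{-1}$, we have $\|U_S-I\|\leq2dY/Z\leq\sigma$. Also $\lambda_S\leq(2Z)^d$, and the entries of $\lambda_SU_S$ are integer polynomials of degree at most $d$ in the entries of $S$.

For nonzero $\xi,w\in\Q^d$, the polynomial $S\mapsto\xi\cdot\lambda_SU_Sw$ is not identically zero. Indeed, as $S$ runs over the real skew-symmetric matrices, $U_S$ covers a neighborhood of $I$ in $SO(d)$. The function $U\mapsto\xi\cdot Uw$ is analytic on this connected group, and it is nonzero because $SO(d)$ is transitive on spheres for $d\geq2$. By the Schwartz--Zippel lemma the polynomial vanishes with probability at most $d/Y$.

Lemma \ref{lem:greedy} now gives $J$ configurations $\lambda_SU_SF$ in general position. Their heights are at most $K=dR(2Z)^d$, and $\log K\ll\log(1/\de)\log(R/\sigma)$. Theorem \ref{thm:general} completes the proof.
\end{proof}

\subsection{Points on a Birch variety.}
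Let $\Psi$ be a system of $E'$ integral forms of degree $r$ in $\nu$ variables. Suppose that the complex locus where its Jacobian has rank less than $E'$ has codimension greater than $E'(E'+1)(r-1)2^{r-1}$. Let $\mathfrak B\subs[-1,1]^\nu$ be a box of side at most one, and let $H$ be large. We use two results of Birch \cite[Theorem 1 and \S4]{Bir}.
\begin{enumerate}
\item[(a)] If $\Psi$ has a non-singular rational zero in the interior of $\mathfrak B$, then it has $\gg H^{\nu-E'r}$ integer zeros in $H\mathfrak B$.
\item[(b)] There are $c>0$ and a set $\mathfrak M\subs\T^{E'}$ of measure $\ll H^{-E'r+1/2}$ such that, uniformly in $\beta\in\R^\nu$,
\[
\int_{\T^{E'}\setminus\mathfrak M}\Bigl|\sum_{u\in H\mathfrak B\cap\Z^\nu}e\bigl(\alpha\cdot\Psi(u)+\beta\cdot u\bigr)\Bigr|\,d\alpha\ll H^{\nu-E'r-c}.
\]
\end{enumerate}
Here $e(t)=e^{2\pi it}$. Birch states (b) for $\beta=0$. The sum enters his proof only through Weyl differencing, and the first differencing removes the linear phase.

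\begin{proof}[Proof of Theorem \ref{thm:forms}]
Write $\Phi(\Delta)=(\ell_{ij})$. Normalize $u_0=0$, so that there are $\nu=kd$ variables, and consider the $E'=E-1$ forms
\[
\Psi_{ij}(u):=\ell_{01}Q(u_i-u_j)-\ell_{ij}Q(u_0-u_1),\qquad i<j,\quad (i,j)\neq(0,1).
\]
A nontrivial linear combination of these is a nontrivial linear combination of the components of $\Phi$. Hence the singular locus of $\Psi$ lies in that of $\Phi$, which has codimension at least $d-E+1$ by \cite[Proposition 1.3]{Mag26}. Thus (a) and (b) apply. If $k=1$ there are no equations, and the counts below are trivial.

By $Q$-regularity, a small rational dilate of a translate of $\Delta$ is a non-singular zero of $\Psi$. Choose a box $\mathfrak B$ around it which contains only non-degenerate simplices. Let $u$ be a uniformly random integer zero of $\Psi$ in $H\mathfrak B$.

Fix $0\neq\zeta\in\Z^\nu$. The number of such zeros with $\zeta\cdot u=0$ is
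\[
\int_{\T^{E'}}\int_0^1\sum_{u\in H\mathfrak B\cap\Z^\nu}e\bigl(\alpha\cdot\Psi(u)+t\,\zeta\cdot u\bigr)\,dt\,d\alpha.
\]
For $\alpha\in\mathfrak M$ the inner integral is $O(H^{\nu-1})$, since a hyperplane contains only that many lattice points of the box. Off $\mathfrak M$ we use (b). Together with (a) this gives $\mathbb P(\zeta\cdot u=0)\ll H^{-c'}$ for some $c'>0$, uniformly in $\zeta$.

Let $q$ be $\ell_{01}$ times a common denominator of $\cP$, and let $v=\cP(qu)$. For distinct $b,b'\in\cP$ and $0\neq\xi\in\Z^d$, the linear form $\xi\cdot\sum_{i\geq1}(b_i-b_i')u_i$ is nonzero. So Lemma \ref{lem:greedy} applies to $v$ with $J=\lceil\de^{-C}\rceil$ and $H=\de^{-O(1)}$. By Theorem \ref{thm:general}, $A$ contains some $x+t\cP(qu)=\cP(x+tqu)$. Finally, $\Phi(x+tqu)=\lambda\Phi(\Delta)$ with $\lambda=(tq)^rQ(u_1)/\ell_{01}\in\N$.
\end{proof}

\section{The counting form and the basic decomposition}

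From now on constants depend only on $d$ and $m$. All functions are real-valued and are extended by zero to $\Z^d$. A \emph{grid of side $L$} is a set $a+q[L]^d$ with $a\in\Z^d$ and $q\in\N$.

Fix configurations $v^{(1)},\dots,v^{(J)}$ in general position of height at most $K$, with $J\geq\max(d,2)$. Let
\[
W:=\prod_{i<j}\ \prod_{y_1<\dots<y_d}\bigl|\det\bigl(v_i^{(y_1)}-v_j^{(y_1)},\dots,v_i^{(y_d)}-v_j^{(y_d)}\bigr)\bigr|.
\]
Each factor is a positive integer at most $d!(2K)^d$, so $W\leq K^{J^{O(1)}}$. Put
\[
T:=\Bigl\lfloor\frac{N}{10dmK}\Bigr\rfloor,\qquad L:=\lceil\sqrt N\rceil .
\]
We assume that $N\geq K^{J^C}$, with $C$ so large that
\begin{equation}\label{eq:sizes}
T\gg N/K,\qquad L\geq J,\qquad K^dWL/N\leq1/J.
\end{equation}
Cut $[N]^d$ into cubes of side $WL$, and cut each cube into residue classes modulo $W$. This gives a family $\cG$ of disjoint grids $a+W[L]^d$, called \emph{cells}, which cover all but $O(N^d/J)$ points. For a cell $\Omega=a+W[L]^d$, let $f_\Omega(z):=f(a+Wz)$ for $z\in[L]^d$.

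For $h=(h_1,\dots,h_s)\in(\Z^d)^s$ write
\[
\partial_hf(x):=\prod_{\omega\in\{0,1\}^s}f(x+\omega\cdot h),\qquad
\partial_h^*f(x):=\prod_{\omega\neq0}f(x+\omega\cdot h).
\]
The Gowers norm of $f:[L]^d\to\R$ is defined by
\[
\|f\|_{U^s}^{2^s}:=L^{-d(s+1)}\sum_{x,h}\partial_hf(x).
\]
It is at most one if $|f|\leq1$.

For functions on $[N]^d$ define the counting form
\begin{equation}\label{eq:count}
\La(f_1,\dots,f_m):=\E_{y\in[J]}\ \E_{t_1,\dots,t_{m-1}\in[T]}\ N^{-d}\sum_{x\in\Z^d}\prod_{i=1}^mf_i\bigl(x+(t_1+\dots+t_{m-1})v_i^{(y)}\bigr).
\end{equation}
If $A$ contains no homothetic copy of any $v^{(y)}$, then $\La(\1_A,\dots,\1_A)=0$. For any $g:[N]^d\to[0,1]$ we have
\begin{equation}\label{eq:decomp}
\La(\1_A,\dots,\1_A)=\La(g,\dots,g)+\sum_{i=1}^m\La(g,\dots,g,\1_A-g,\1_A,\dots,\1_A),
\end{equation}
with $\1_A-g$ in the $i$-th place. The next three propositions bound the main term, bound the error terms, and construct $g$. Put $c_0:=1/(20m)$.

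\begin{prop}\label{prop:main}
If $g:[N]^d\to[0,(1+c_0)\alpha]$ has mean at least $(1-c_0)\alpha>0$, then $\La(g,\dots,g)\geq\frac12(\alpha/2)^m$.
\end{prop}

\begin{prop}\label{prop:error}
There are $s\geq2$ and $C_0$, depending only on $d$ and $m$, such that for all $f_1,\dots,f_m:[N]^d\to[-1,1]$ and each $i$,
\[
|\La(f_1,\dots,f_m)|^{C_0}\ll J^{-1}+J^{C_0}\max_{\Omega\in\cG}\|(f_i)_\Omega\|_{U^s}.
\]
\end{prop}

\begin{prop}\label{prop:model}
Let $s$ be as above and let $0<\eta\leq1/3$. There is $X_0\leq\exp(\log^C(1/\eta))$ with the following property. Suppose that $\log L\geq X_0$ and $0\leq\beta\leq1$, and that $B\subs[L]^d$ has relative density at most $\beta$ in every grid of side at least $L^{1/X_0}$ contained in $[L]^d$. Then there is $g:[L]^d\to[0,\beta]$ with
\[
\|\1_B-g\|_{U^s}\leq\eta,\qquad \bigl|\E_{[L]^d}(\1_B-g)\bigr|\leq\eta.
\]
\end{prop}

\section{Proof of Theorem \ref{thm:general}}

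We prove the three propositions in order, and then carry out the density increment.

\subsection{The main term.}
\begin{proof}[Proof of Proposition \ref{prop:main}]
The nonnegative function $(1+c_0)\alpha-g$ has mean at most $2c_0\alpha$. Hence $g<\alpha/2$ at no more than $4c_0N^d=N^d/(5m)$ points of $[N]^d$. Fix $y$ and $t_1,\dots,t_{m-1}$ in \eqref{eq:count}. Each shift has sup norm at most $mTK\leq N/(10d)$, so for at least $\frac45N^d$ values of $x$ all $m$ points lie in $[N]^d$. For at most $\frac15N^d$ of these does one of the points satisfy $g<\alpha/2$.
\end{proof}

\subsection{Box norms and concatenation.}
Write $\int f:=N^{-d}\sum_xf(x)$. Let $\cB$ be the class of functions $f:\Z^d\to[-1,1]$ supported on at most $N^d$ points. It is closed under translations and products.

A \emph{direction} is the law of $a-a'$, where $a,a'$ are independent copies of a finitely supported random element of $\Z^d$. Directions are symmetric, and a convolution of directions is a direction. For a nonempty list $\kappa=(\kappa_1,\dots,\kappa_k)$ of directions and $f\in\cB$, put
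\[
[f]_\kappa:=\E_{h\sim\kappa}\int\partial_hf,
\]
where the $h_j\sim\kappa_j$ are independent. This does not depend on the order of the list, and
\[
[f]_{\kappa,\kappa'}=\E_{h\sim\kappa'}[\partial_hf]_\kappa.
\]
If $\mu$ is the law of $a-a'$, then $[f]_\mu=\int(\E_af(\cdot+a))^2$. It follows that $0\leq[f]_\kappa\leq1$. Since averaging translates is a contraction on $\ell^2$, it also follows that
\begin{equation}\label{eq:monotone}
[f]_{\mu*\rho,\kappa}\leq[f]_{\rho,\kappa}
\end{equation}
for all directions $\mu,\rho$. The Gowers--Cauchy--Schwarz inequality gives, for $f_0,f_1\in\cB$,
\begin{equation}\label{eq:GCS}
\Bigl|\E_{h\sim\kappa}\int f_0\,\partial_h^*f_1\Bigr|^{2^k}\leq[f_0]_\kappa[f_1]_\kappa^{2^k-1}\leq[f_0]_\kappa .
\end{equation}

The next two lemmas are the concatenation argument of \cite{Kuca,KKL}.

\begin{lem}\label{lem:concat}
Let $y,y'$ be independent copies of a random variable with finitely many values. Let $\mu_y$ be a direction and $\kappa_y$ a list of $k\geq0$ directions, both depending on $y$. Let $\tau$ be a possibly empty list of directions not depending on $y$. Then, for $f\in\cB$,
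\[
\bigl(\E_y[f]_{\mu_y,\kappa_y,\tau}\bigr)^{2^{2k+1}}\leq\E_{y,y'}[f]_{\mu_y*\mu_{y'},\,\kappa_y,\,\kappa_{y'},\,\tau}.
\]
\end{lem}

\begin{proof}
We may assume that $\tau$ is empty, by applying that case to $\partial_hf$, $h\sim\tau$, and using Jensen's inequality. Then $[f]_{\mu_y,\kappa_y}=\int fD_y$, where
\[
D_y:=\E_{a\sim\mu_y}\E_{h\sim\kappa_y}\ f(\cdot+a)\,\partial_h^*(\partial_af).
\]
By Cauchy--Schwarz,
\[
\bigl(\E_y[f]_{\mu_y,\kappa_y}\bigr)^2\leq\int(\E_yD_y)^2=\E_{y,y'}\E_{a\sim\mu_y}\E_{a'\sim\mu_{y'}}\,I,
\]
where, with $f_0:=f(\cdot+a)f(\cdot+a')$, $f_1:=\partial_af$ and $f_2:=\partial_{a'}f$,
\[
I:=\E_{h\sim\kappa_y}\E_{h'\sim\kappa_{y'}}\int f_0\,\partial_h^*f_1\,\partial_{h'}^*f_2.
\]
Note that $f_0$ is a translate of $\partial_{a'-a}f$, and that $a'-a\sim\mu_y*\mu_{y'}$. If $k=0$ then $I=\int f_0$ and we are done. Otherwise, \eqref{eq:GCS} in the variable $h$ gives
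\[
|I|^{2^k}\leq\E_{h'}[f_0\,\partial_{h'}^*f_2]_{\kappa_y}=\E_h\E_{h'}\int\partial_hf_0\ \partial_{h'}^*(\partial_hf_2).
\]
Applying \eqref{eq:GCS} in the variable $h'$, we get
\[
|I|^{4^k}\leq\E_h[\partial_hf_0]_{\kappa_{y'}}=[\partial_{a'-a}f]_{\kappa_y,\kappa_{y'}}.
\]
Now average over $y,y',a,a'$ and use Jensen's inequality.
\end{proof}

Suppose we are given directions $\mu_{1,y},\dots,\mu_{k,y}$ and independent copies $y_1,\dots,y_n$ of $y$. For $j\in[k]$ and nonempty $S\subs[n]$, let $\mu_{j,S}$ be the convolution of the $\mu_{j,y_a}$, $a\in S$.

\begin{lem}\label{lem:iterate}
There are $n$, $C$ and a nonempty finite list $\mathcal L$ of pairs $(j,S)$ with $|S|\geq d$, all depending only on $k$ and $d$, such that for $f\in\cB$
\[
\bigl(\E_y[f]_{\mu_{1,y},\dots,\mu_{k,y}}\bigr)^C\leq\E_{y_1,\dots,y_n}[f]_{(\mu_{j,S})_{(j,S)\in\mathcal L}}.
\]
\end{lem}

\begin{proof}
We first obtain a list with $|S|=2$ throughout. Start from the list of the pairs $(j,\{1\})$, $j\in[k]$. As long as the list contains a pair $(j,\{a\})$, freeze all variables except $y_a$ and apply Lemma \ref{lem:concat}. Take $\mu$ to be this pair, $\kappa$ the other pairs containing $a$, and $\tau$ the pairs not containing $a$. Then use Jensen's inequality in the frozen variables.

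This step introduces a new index $a'$. It replaces $(j,\{a\})$ by $(j,\{a,a'\})$, and it adds, for every other pair containing $a$, a copy with $a'$ in place of $a$. Let $b_a$ be the number of pairs with $S=\{a\}$. After the step both $a$ and $a'$ have $b_a-1$ such pairs, and the other indices are unaffected. So $\sum_a(3^{b_a}-1)$ strictly decreases, and the process ends after a bounded number of steps.

Now regard $(y_1,\dots,y_n)$ as a single random variable and apply what we have proved to the new list. Each direction is replaced by convolutions of two independent copies of it, so $|S|$ doubles. Repeat until $|S|\geq d$.
\end{proof}

\subsection{The error terms.}
\begin{proof}[Proof of Proposition \ref{prop:error}]
By symmetry take $i=m$, and write $f=f_m$. For $j<m$ let $w_{j,y}:=v_m^{(y)}-v_j^{(y)}$. Let $\mu_{j,y}$ be the law of $(t-t')w_{j,y}$, with $t,t'$ independent and uniform in $[T]$.

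Fix $y$ and replace $x$ by $x-\sum_{j<m}t_jv_j^{(y)}$ in \eqref{eq:count}. For $j<m$ the factor $f_j$ then does not depend on $t_j$, and the last factor is $f(x+\sum_jt_jw_{j,y})$. For each $x$, $m-1$ applications of Cauchy--Schwarz bound the average over $t_1,\dots,t_{m-1}$ by $b(x)\geq0$, where
\[
b(x)^{2^{m-1}}=\E_{t^0,t^1\in[T]^{m-1}}\prod_{\omega\in\{0,1\}^{m-1}}f\Bigl(x+\sum_jt_j^{\omega_j}w_{j,y}\Bigr).
\]
The function $b$ is supported on at most $(2N)^d$ points. So H\"older's inequality in $x$ and $y$ gives
\[
|\La|^{2^{m-1}}\ll\E_y[f]_{\mu_{1,y},\dots,\mu_{m-1,y}}.
\]
Apply Lemma \ref{lem:iterate}, and let $u=|\mathcal L|$. Two of $y_1,\dots,y_n$ coincide with probability $O(1/J)$. It therefore suffices to bound $[f]_{(\mu_{j,S})}$ when they are all distinct.

Let $L_0:=\lfloor L/J\rfloor$. Let $\rho_0$ be the law of the difference of two independent uniform points of $[L_0]^d$, and let $\rho$ be its dilate by $W$. Fix $(j,S)\in\mathcal L$. By general position, $\mu_{j,S}$ is the law of a sum of independent terms which include $t_1w_1,\dots,t_dw_d$. Here the $t_a$ are uniform in $[T]$, and $w_1,\dots,w_d$ are linearly independent vectors of sup norm at most $2K$ whose determinant divides $W$.

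By Cramer's rule, every point in the support of $\rho$ equals $\sum_an_aw_a$ with integers $n_a\ll K^{d-1}WL_0$. Translating by such a point changes $\mu_{j,S}$ by at most $2\sum_a|n_a|/T$ in $\ell^1$. By \eqref{eq:sizes},
\[
\|\mu_{j,S}-\mu_{j,S}*\rho\|_{\ell^1}\ll K^dWL/N\leq1/J.
\]
Since $|\int\partial_hf|\leq1$, we may replace each $\mu_{j,S}$ by $\mu_{j,S}*\rho$ at a cost of $O(1/J)$. Then \eqref{eq:monotone} gives
\[
[f]_{(\mu_{j,S})}\leq[f]_{\rho,\dots,\rho}+O(1/J),
\]
with $u$ copies of $\rho$.

All but $O(N^d/J)$ points $x\in[N]^d$ lie in a cell, more than $uL_0$ steps from its boundary. For such $x$, all the points $x+\omega\cdot h$ with $h_1,\dots,h_u\sim\rho$ lie in the same cell. Hence
\[
[f]_{\rho,\dots,\rho}\leq O(1/J)+\max_{\Omega\in\cG}\ \E_{h_1,\dots,h_u\sim\rho_0}\Bigl|L^{-d}\sum_z\partial_hf_\Omega(z)\Bigr|.
\]
Since $\rho_0\leq L_0^{-d}$ pointwise, Cauchy--Schwarz bounds the last average by
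\[
\Bigl(L_0^{-du}L^{-2d}\sum_h\Bigl(\sum_z\partial_hf_\Omega(z)\Bigr)^2\Bigr)^{1/2}
=(L/L_0)^{du/2}\|f_\Omega\|_{U^{u+1}}^{2^u}\leq(2J)^{du/2}\|f_\Omega\|_{U^{u+1}}.
\]
This proves the proposition with $s=u+1$.
\end{proof}

\subsection{Nilsequences on grids.}
We recall the standard facts that we need; see \cite[\S2 and \S6]{GT12}. A nilmanifold $G/\Gamma$ of degree at most $s$ and dimension $D$ comes with a filtration $G=G_1\supseteq\dots\supseteq G_{s+1}=\{1\}$, where $[G_i,G_j]\subs G_{i+j}$, and with an adapted Mal'cev basis $e_1,\dots,e_D$ of its Lie algebra.
\begin{itemize}
\item Each $p\in G$ is uniquely $\exp(t_1e_1)\cdots\exp(t_De_D)$. We write $\psi(p)=(t_1,\dots,t_D)$, and then $\Gamma=\psi^{-1}(\Z^D)$.
\item The coordinates have non-decreasing weights in $[s]$, and $G_j$ consists of the elements whose coordinates of weight less than $j$ vanish.
\item A map $p:\Z^d\to G$ is \emph{polynomial} if each coordinate of weight $j$ is a real polynomial of degree at most $j$. Polynomial maps form a group under pointwise multiplication.
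\item $G$ has a right-invariant metric with $\dist(p,1)\leq|\psi(p)|_\infty$, and $G/\Gamma$ has the quotient metric.
\end{itemize}
A \emph{$(D,M)$-nilsequence} is a function $\phi(x)=\Theta(p(x)\Gamma)$ on $\Z^d$ of the following kind. The nilmanifold has degree at most $s$, dimension at most $D$, and structure constants bounded by $M$. The map $p$ is polynomial, and $\Theta:G/\Gamma\to[-1,1]$ is $M$-Lipschitz. We always take $D,M\geq2$.

\begin{thm}[Leng--Sah--Sawhney]\label{thm:inverse}
Let $0<\eta\leq1/3$, and let $f:[L]^d\to[-1,1]$ satisfy $\|f\|_{U^s}\geq\eta$. Then $\E_{[L]^d}f\phi\geq\eps$ for some $(D,M)$-nilsequence $\phi$, where
\[
D=\log^C(1/\eta),\qquad M=\eps^{-1}=\exp(\log^C(1/\eta)).
\]
\end{thm}

For $d=1$ this is \cite[Theorem 1.2]{LSS1}, after taking real or imaginary parts and changing sign if necessary. For general $d$, let $\iota(x)=\sum_jx_j(2L)^{j-1}$. This maps $[L]^d$ injectively into $[(2L)^d]$, and it preserves additive quadruples in both directions. It therefore preserves parallelepipeds in both directions. So $f\circ\iota^{-1}$, extended by zero, has Gowers norm $\gg\eta$ on $[(2L)^d]$. Apply the case $d=1$ to it, and compose the resulting nilsequence with the linear map $\iota$.

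We also need Schmidt's theorem on small fractional parts \cite{Sch}, in the form explicit in $n$ given in \cite{LM11} and \cite[\S2]{LSS2}. For each $j\geq1$ there is $c_j>0$ such that, for all real $\alpha_1,\dots,\alpha_n$ and $H\geq1$, some integer $1\leq q\leq H$ satisfies
\begin{equation}\label{eq:schmidt}
\max_i\|q^j\alpha_i\|_{\R/\Z}\ll_jn^2H^{-c_j/n^2}.
\end{equation}

\begin{lem}\label{lem:poly}
Let $n\geq2$, $0<\eps\leq1/2$ and $\log L\geq n^C\log(1/\eps)$. Let $P_1,\dots,P_n$ be real polynomials on $\Z^d$ of degree at most $s$. Then all but $\eps L^d$ points of $[L]^d$ can be partitioned into grids $a+q[L']^d$, with $L'\geq L^{n^{-C}}$, on each of which
\[
|P_i(a+qz)-Z_i(z)-\theta_i|\leq\eps\qquad(z\in[L']^d,\ i\in[n]).
\]
Here $\theta_i\in[0,1)$ and the integer polynomials $Z_i$, of degree at most $\deg P_i$, depend on the grid.
\end{lem}

\begin{proof}
We remove the degrees $j=s,\dots,1$ in turn. Suppose that the current grids have side $L_j$, where $L_s=L$. Suppose that on each of them, identified with $[L_j]^d$, every $P_i$ is the sum of an integer polynomial, an error of size at most $(s-j)\eps/s$, and a polynomial $P_i'$ of degree at most $j$. Both polynomials are to have degree at most $\deg P_i$.

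Apply \eqref{eq:schmidt}, with $H=L_j^{1/2}$, to the $O(n)$ coefficients $\alpha$ of the monomials of degree $j$ in the $P_i'$. This gives $q\leq L_j^{1/2}$ with $\|q^j\alpha\|_{\R/\Z}\ll n^2L_j^{-c/n^2}$ for all of them, where $0<c\leq1/2$. Put $L_{j-1}:=\lceil L_j^{c/(2sn^2)}\rceil$. Partition $[L_j]^d$ into grids $a+q[L_{j-1}]^d$, discarding a proportion at most $dqL_{j-1}/L_j\ll L_j^{-1/4}$.

The part of degree $j$ of $P_i'(a+qz)$ has coefficients $q^j\alpha$. So on $[L_{j-1}]^d$ it differs from an integer polynomial by $O(n^2L_j^{-c/(2n^2)})$. For large $C$, this error and the discarded proportion are both at most $\eps/s$, which completes the step. After $s$ steps the $P_i'$ are constants, and we move their integer parts into the $Z_i$.
\end{proof}

\begin{lem}\label{lem:nil}
Let $\phi_1,\dots,\phi_n$ be $(D,M)$-nilsequences, let $0<\eps\leq1/2$, and suppose that $\log L\geq(nD)^C\log(M/\eps)$. Then all but $\eps L^d$ points of $[L]^d$ can be partitioned into grids of side at least $L^{(nD)^{-C}}$, on each of which every $\phi_i$ oscillates by at most $\eps$.
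\end{lem}

\begin{proof}
We first claim that, if $p,p'\in G$ have all coordinates in $[-2,2]$, then
\begin{equation}\label{eq:metric}
\dist(p,p')\leq D(2DM)^{sD}\,|\psi(p)-\psi(p')|_\infty.
\end{equation}
For $Y$ in the Lie algebra, right-invariance gives $\dist(\exp Y,1)\leq k|\psi(\exp(Y/k))|_\infty$, which tends to $|Y|_\infty$ as $k\to\infty$. Changing the $l$-th coordinate by $\tau$ multiplies an element on the left by $\exp(\tau\Ad(w)e_l)$. Here $w$ is a product of fewer than $D$ factors $\exp(t_ie_i)$ with $|t_i|\leq2$. As $\operatorname{ad}e_i$ has $\ell^\infty$ operator norm at most $DM$ and its $s$-th power vanishes, each factor has $\|\Ad\|\leq(2DM)^s$. Changing the coordinates one at a time proves \eqref{eq:metric}.

Put $\eps':=\eps/(2sMD(2DM)^{sD})$. We treat the weights $j=1,\dots,s$ in turn. Suppose that on each current grid every $\phi_i$ is represented by a polynomial map $p_i$ whose coordinates of weight less than $j$ stay within $\eps'$ of constants in $[0,1)$. Apply Lemma \ref{lem:poly} on this grid, with $\eps'$ in place of $\eps$, to the coordinates of weight $j$ of all the $p_i$. These are at most $nD$ polynomials, of degree at most $j$.

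On a resulting subgrid, let $\gamma_i$ be the map whose coordinates of weight $j$ are the corresponding integer polynomials and whose other coordinates vanish. It is polynomial and takes values in the lattice, so $p_i\gamma_i^{-1}$ is a polynomial map which also represents $\phi_i$. Since $G_j/G_{j+1}$ is abelian, this replacement leaves the coordinates of weight less than $j$ unchanged and subtracts the integer polynomials from those of weight $j$. This completes the step.

After $s$ steps we have discarded at most $s\eps'L^d$ points, and on each grid all coordinates stay within $\eps'$ of constants in $[0,1)$. By \eqref{eq:metric} each $\phi_i$ oscillates by at most $\eps$. Since $\log(1/\eps')\leq D^{O(1)}\log(M/\eps)$, the size conditions hold at every step if $C$ is large.
\end{proof}

\subsection{The dense model.}
\begin{proof}[Proof of Proposition \ref{prop:model}]
Take $D,M,\eps$ from Theorem \ref{thm:inverse}; we may assume $\eps\leq\eta$. Let $\cN$ be the set of $(D,M)$-nilsequences restricted to $[L]^d$. It contains the constants $\pm1$. So it suffices to find $g:[L]^d\to[0,\beta]$ with
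\[
\E(\1_B-g)\phi<\eps\qquad\text{for all }\phi\in\cN,
\]
where $\E$ is the average over $[L]^d$.

Suppose there is no such $g$. By the minimax theorem, some $\phi$ in the closed convex hull of $\cN$ satisfies $\E(\1_B-g)\phi\geq\eps$ for every $g:[L]^d\to[0,\beta]$. Taking $g=\beta\1_{\{\phi>0\}}$, we find for the positive part $\phi_+$ that
\[
\E(\1_B-\beta)\phi_+\geq\eps.
\]
Approximate $\phi$ by a convex combination of elements of $\cN$, and sample $n=\lceil100\eps^{-2}\rceil$ terms independently from it. By the second moment method there is an average $\phi'$ of $n$ elements of $\cN$ with $\E|\phi-\phi'|\leq\eps/5$. Hence $\E(\1_B-\beta)\phi'_+\geq4\eps/5$.

Apply Lemma \ref{lem:nil} to these $n$ nilsequences, with $\eps/5$ in place of $\eps$. If $X_0=\exp(\log^C(1/\eta))$ with $C$ large, the lemma applies and gives grids of side at least $L^{1/X_0}$. On each of them $\phi'_+$ is within $\eps/5$ of a nonnegative constant, and $\1_B-\beta$ has non-positive mean. The uncovered points contribute at most $\eps/5$. Thus $\E(\1_B-\beta)\phi'_+\leq2\eps/5$, a contradiction.
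\end{proof}

\subsection{The density increment.}
\begin{proof}[Proof of Theorem \ref{thm:general}]
By discarding configurations we may assume that $J=\lceil\de^{-C_1}\rceil$, where $C_1$ is a large constant. Put $\eta:=J^{-C_0-1}$, and let $X_0$ be given by Proposition \ref{prop:model}. Choose $X=\exp(\log^{C_2}(1/\de))$ so large that $X\geq3X_0$ and that $\log N\geq X\log K$ implies \eqref{eq:sizes}. That inequality then also implies $\log L\geq X_0$.

\emph{Claim.} Suppose that $\log N\geq X\log K$, and that $A\subs[N]^d$ has density $\alpha\geq\de$ and contains no homothetic copy of any $v^{(y)}$. Then $A$ has relative density greater than $(1+c_0)\alpha$ in some grid of side at least $N^{1/X}$ contained in $[N]^d$.

Suppose not, and put $\beta:=\min(1,(1+c_0)\alpha)$. For a cell $a+W[L]^d$, the map $z\mapsto a+Wz$ takes grids of side at least $L^{1/X_0}$ to grids of side at least $N^{1/X}$. So Proposition \ref{prop:model} applies in every cell. Put the resulting functions together, and set $g=0$ outside the cells. We obtain $g:[N]^d\to[0,\beta]$ with
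\[
\max_{\Omega\in\cG}\|(\1_A-g)_\Omega\|_{U^s}\leq\eta,\qquad
\E_{[N]^d}\,g\geq\alpha-\eta-O(1/J)\geq(1-c_0)\alpha.
\]
Propositions \ref{prop:main} and \ref{prop:error} and the decomposition \eqref{eq:decomp} give
\[
0=\La(\1_A,\dots,\1_A)\geq\tfrac12(\de/2)^m-O(J^{-1/C_0}).
\]
This is false if $C_1$ is large, and the claim follows.

Now let $A$ be as in the theorem, and suppose that it contains no homothetic copy of any $v^{(y)}$. If $a+q[N']^d$ is a grid, then $\{z\in[N']^d:\ a+qz\in A\}$ has the same property, for the same configurations. So the claim can be iterated. Each step multiplies the density by more than $1+c_0$ and divides the logarithm of the side by at most $X$. After $n=O(\log(1/\de))$ steps the density would exceed one. Hence the size condition fails at some step, and
\[
\log N<X^{n+1}\log K\leq\exp(\log^C(1/\de))\log K
\]
for a suitable $C=C(d,m)$. This contradicts the hypothesis on $N$.
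\end{proof}

\end{document}
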